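# Decomposition rank and strong quasidiagonality for locally compact groups of polynomial growth

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A C\*-algebra is *strongly quasidiagonal* if all its irreducible representations, equivalently all its representations, are quasidiagonal [Ha]. Finite decomposition rank, dr < ∞, is a quantitative property that implies both strong quasidiagonality [KW, Thm. 5.3] and finite nuclear dimension. A real Lie algebra is of *type R* if every ad X has purely imaginary spectrum.

### Known results

Beltiţă and Beltiţă [BB1, Thm. 1.1] proved that for a simply connected solvable Lie group G of type I, C\*(G) is strongly quasidiagonal if and only if its Lie algebra is of type R. The best related results I know are these.

* If G is connected and Prim C\*(G) is T₁, then C\*(G) is strongly quasidiagonal. If G is also a simply connected Lie group, then C\*(G) is AF-embeddable. For simply connected solvable groups, T₁ is equivalent to AF-embeddability of all primitive quotients [BB2].
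* For finitely generated virtually nilpotent *discrete* groups, C\*(G) has finite decomposition rank [EGM] and its primitive quotients satisfy the UCT [Eck].
* The nuclear dimension of C\*(G) is finite for simply connected nilpotent Lie groups [BB3] and for virtually polycyclic groups [EW].

Nuclear dimension can be bounded using composition series. Decomposition rank cannot, because its finiteness does not pass to extensions.

### New results

Let 𝒮 be the class of simple separable nuclear C\*-algebras that satisfy the UCT, have a nonzero densely defined lower semicontinuous trace, and have decomposition rank at most 1.

**Theorem A.** *Let G be any compactly generated locally compact group of polynomial growth. Then dr C\*(G) < ∞, and every primitive quotient of C\*(G) belongs to 𝒮. In particular C\*(G) is strongly quasidiagonal. If G is second countable, C\*(G) embeds into a simple AF algebra.*

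The next theorem removes "simply connected", "type I" and "Lie" from [BB1], weakens "solvable" to "amenable", and strengthens the conclusion.

**Theorem B.** *For a connected amenable locally compact group G, the following are equivalent.*

1. *C\*(G) is strongly quasidiagonal.*
2. *G has polynomial growth.*
3. *dr C\*(G) < ∞.*
4. *Every primitive quotient of C\*(G) belongs to 𝒮.*
5. *For no irreducible representation π does π(C\*(G)) + ℂ1 contain a non-unitary isometry.*

*For a Lie group, (2) means that the Lie algebra is of type R. In that case* $\operatorname{dr}C^*(G)\le 2^{1+3\rho/2}-1$, *where ρ is the dimension of the radical.*

The strong quasidiagonality theorem of [BB2] can be strengthened in the same way, including for non-amenable groups.

**Theorem C.** *If G is a connected locally compact group and Prim C\*(G) is T₁, then dr C\*(G) < ∞.*

To my knowledge, finite decomposition rank is new even for the class of simply connected nilpotent Lie groups. Strong quasidiagonality and AF-embeddability also appear to be new in the generality of Theorem A.

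Parts of Theorem B were known. The implication (2)⇒(1) is in [BB2], and (2)⇒(4) can be deduced from [MR, Po]. The implication (1)⇒(2) for simply connected solvable groups follows from the arguments of [BB1, BB2].

Section 7 shows that neither connectedness nor amenability can be dropped from Theorem B. I do not classify the non-amenable connected groups with strongly quasidiagonal C\*-algebra.

The proof of Theorem A repeatedly fibres the algebra over finite-dimensional Hausdorff spaces until the fibres are sums of simple algebras. For discrete nilpotent groups this strategy is due to Eckhardt and McKenney (see [EGM]), who fibre over the dual of the centre. Our groups may have trivial centre, so the fibrations come from dynamics instead.

## 2. Tools

Spaces called X or Y are second countable, locally compact and Hausdorff. We write h(Γ) for Hirsch length, 𝒦 for the compact operators, and A|F for the quotient of A given by a closed set F ⊂ Prim A.

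We use freely the Mackey machine and Green's imprimitivity theorem [Wi], the stabilization trick for twisted actions [PR], and the permanence properties of dr in [KW, §3].

Say that a separable C\*-algebra A has **level ≤ m** if $\operatorname{dr}A+1\le2^{m+1}$ and all its primitive quotients lie in 𝒮. This property passes to quotients, countable direct sums and Morita equivalent separable algebras.

**Lemma 2.1** (cf. [Ca, Lemma 3.1]). *If A is a separable C₀(X)-algebra and dim X ≤ d, then*
$$\operatorname{dr}A+1\le(d+1)\sup_x(\operatorname{dr}A_x+1).$$
*If all fibres have level ≤ m, then A has level ≤ m + d.*

*Proof.* Suppose all fibres have dr ≤ k. Fix a finite set of contractions in A and ε > 0. In each fibre choose a (k+1)-colourable completely positive contractive approximation $(\psi_x,\varphi_x)$ to within ε. Lift the order zero summands of $\varphi_x$ to A, using projectivity of cones over finite-dimensional algebras. By upper semicontinuity, on a neighbourhood of x the lift $\tilde\varphi_x$ has norm less than 1 + ε and the approximation error is less than ε.

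Take a compact set outside which the given elements have norm less than ε. Cover it by a finite (d+1)-colourable refinement of these neighbourhoods, with subordinate partition of unity $(f_i)$. Then $\bigoplus_i\psi_{x_i}$ and $(1+\varepsilon)^{-1}\sum_i f_i\tilde\varphi_{x_i}$ form a contractive approximation with (d+1)(k+1) colours and error O(ε).

The last assertion follows because $d+1\le2^d$ and every irreducible representation factors through a fibre. ∎

We usually apply this as follows. If a discrete group Γ acts on A and f: Prim A → X is continuous and invariant, then A⋊Γ is a C₀(X)-algebra with fibres (A|f⁻¹(x))⋊Γ. Passing to these fibres is called *localizing, at cost dim X*.

**Lemma 2.2.** *Let a second countable Lie group Λ act continuously on Y. Let Λ′ ⊂ Λ₁ ⊂ Λ be closed subgroups, with Λ′ normal in Λ and of finite index in Λ₁. Assume that*

*(a) the action is transitive, or*

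*(b) the action is minimal and Λ/Λ′ is compact.*

*Then there is a continuous map from Y onto a space X with dim X ≤ dim Λ − dim Λ₁, whose fibres are minimal closed Λ₁-invariant sets.*

*Proof.* It suffices to find a closed subgroup Λ″ ⊃ Λ′ and a continuous equivariant map Y → Λ/Λ″ with Λ′-minimal fibres. We then take X to be the quotient of the manifold Λ/Λ″ by the finite group Λ₁/Λ′.

In case (a), write $Y=\Lambda/\Lambda_y$ and put $\Lambda''=\overline{\Lambda'\Lambda_y}$. The fibres are minimal because Λ′ is normal.

In case (b), write Λ = Λ′E with E compact. The Λ-translates of any compact set with nonempty interior cover Y. Hence some compact set meets every Λ′-orbit, and Zorn's lemma gives a minimal closed Λ′-invariant set Y₀. The set ΛY₀ = EY₀ is closed and invariant, so it equals Y. Translates of Y₀ are Λ′-minimal, so they are equal or disjoint. Let Λ″ be the stabilizer of Y₀, and send gY₀ to gΛ″. The preimage of a closed set has the form E′Y₀ with E′ compact, so this map is continuous. ∎

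**Schur covers.** Let H be finitely generated and virtually nilpotent. By the universal coefficient theorem there is a central extension
$$1\to H_2(H;\mathbb Z)\to H^\sharp\to H\to1$$
of which every central extension of H by 𝕋 is a push-out. So $H^\sharp$ maps, over H, to each such extension, and every twisted algebra C\*(H,ω) is a quotient of $C^*(H^\sharp)$. This device is also used in [EW].

The group $H^\sharp$ is finitely generated and virtually nilpotent. Transfer to a torsion-free nilpotent subgroup of finite index gives $\operatorname{rank}H_2(H;\mathbb Z)\le\binom{h(H)}2$. Hence
$$h(H^\sharp)\le h(H)^2.\tag{2.1}$$

## 3. Minimal actions on continuous-trace algebras

**Theorem 3.1.** *Let a finitely generated virtually nilpotent group Γ act on a separable continuous-trace algebra D whose spectrum Y is finite-dimensional. If the action on Y is minimal, then D⋊Γ has level ≤ h(Γ).*

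No freeness is assumed, and the bound does not depend on dim Y.

**Lemma 3.2.** *In this situation every simple direct summand of D⋊Γ belongs to 𝒮.*

*Proof.* The theorem of Hirshberg and Wu ([HW]; see also [EW, §1.1]) says that D⋊Γ has finite nuclear dimension if the algebras $D_y\rtimes H$, for y ∈ Y and $H\le\Gamma_y$, have uniformly bounded nuclear dimension. Here $D_y$ is elementary, so $D_y\rtimes H\cong D_y\otimes C^*(H,\omega)$ for some cocycle ω. By [EW, Thm. A], the nuclear dimension of the C\*-algebra of a virtually polycyclic group is bounded in terms of its Hirsch length. So (2.1) gives the uniform bound.

For finite H ≤ Γ the algebra D⋊H is of type I. Since Γ is amenable, it follows that D⋊Γ satisfies the UCT ([HK] and [MN, §9]). So do its direct summands.

A cocompact action of a supramenable group on a locally compact space preserves a nonzero Radon measure [KMR]. Groups of polynomial growth are supramenable, so Y carries such a measure μ. It has full support by minimality. Compose $d\mapsto\int\operatorname{Tr}d(y)\,d\mu(y)$ with the conditional expectation onto D. This gives a faithful densely defined lower semicontinuous trace on D⋊Γ.

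Finally, a simple separable algebra with finite nuclear dimension, the UCT and such a trace has dr ≤ 1. This is [CE, Thm. B and §7], combined with quasidiagonality of its traces [TWW]. ∎

*Proof of Theorem 3.1.* We use induction on h(Γ). Fix a torsion-free nilpotent normal subgroup N of finite index.

**Making the isotropy constant.** Suppose $y\mapsto A_y$ is a Γ-equivariant family of subgroups of N such that every set $\{y:s\in A_y\}$ is open. Then the family is locally constant. Indeed, N is Noetherian, so some $A_y$ is maximal in the family. This group is finitely generated, so $A_{y'}\supset A_y$, and hence $A_{y'}=A_y$, for y′ near y. By minimality the translates of this neighbourhood cover Y.

Apply this first to
$$H_y=\{s\in N: s\text{ fixes a neighbourhood of }y\text{ pointwise}\}.$$
If s and t commute and fix y, let $c_y(s,t)\in\mathbb T$ be the commutator of unitaries implementing them on $D_y$. Spectrum-fixing automorphisms of a continuous-trace algebra are locally inner [RW, §5.4]. So $c_y(s,t)$ is continuous in y on any open set fixed pointwise by s and t. The observation also applies to the subgroups
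$$\Sigma_y=\{s\in Z(H_y): c_{y'}(s,\cdot)\equiv1\text{ on }H_y\text{ for all }y'\text{ near }y\}.$$

Thus $y\mapsto(H_y,\Sigma_y)$ is locally constant, and Γ permutes its level sets transitively. Let Y₀ be a level set and Γ₀ its stabilizer. Then Γ₀ acts minimally on Y₀, and D⋊Γ is Morita equivalent to (D|Y₀)⋊Γ₀. Replace (Γ, N, Y) by (Γ₀, N∩Γ₀, Y₀). We may now assume that $H_y=H$ and $\Sigma_y=\Sigma$ are constant, hence normal in Γ.

**Case 1: Σ is trivial.** This includes the case h(Γ) = 0. The closed sets
$$\operatorname{Fix}(t)\quad(t\in N\setminus H),\qquad\{y:c_y(s,\cdot)\equiv1\text{ on }H\}\quad(1\ne s\in Z(H))$$
have empty interior. By Baire's theorem the complement Y\* of their union is dense.

By [Pa], a twisted C\*-algebra of a countable nilpotent group is simple if the group has no nontrivial finite conjugacy class that is regular for the cocycle. Finite conjugacy classes in H are central, as H is torsion-free nilpotent. So $D_y\rtimes H$ is simple for y ∈ Y\*.

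We claim that every nonzero ideal J of D⋊N meets D. Let $E_H$ be the conditional expectation onto the C₀(Y)-algebra D⋊H. The expectation onto D of a nonzero positive element of J is nonzero at some y ∈ Y\*. So the image of $E_H(J)$ in $D_y\rtimes H$ is a nonzero ideal, and is therefore dense. Choose d ∈ D and b ∈ J with
$$\|d(y)\|=1,\qquad\|(E_H(b)-d)(y)\|<\tfrac14 .$$
If $f\in C_c(Y,[0,1])$ has f(y) = 1 and small enough support, then
$$\|f(E_H(b)-d)f\|<\tfrac14,\qquad\|f(b-E_H(b))f\|<\tfrac14 .$$
The first inequality holds by upper semicontinuity. The second holds because every element of N∖H moves y. So fdf has norm at least 1 and distance less than ½ from J. The quotient map by J is therefore not injective on D, which proves the claim.

By minimality, D⋊N has no nontrivial Γ-invariant ideal. Now D⋊Γ is a twisted crossed product of D⋊N by the finite group Γ/N. A crossed product by a finite group action with no nontrivial invariant ideal is a finite direct sum of simple algebras [Ri, Thm. 3.1]. By stabilization and Lemma 3.2, D⋊Γ has level ≤ 0.

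**Case 2: Σ is nontrivial.** Since N is nilpotent, Z = Σ∩Z(N) is nontrivial. It is normal in Γ, and $Z\cong\mathbb Z^r$ with r ≥ 1. Locally on Y, a basis of Z is implemented by unitary multipliers of D. These commute, by the definition of Σ. So D′ = D⋊Z is locally $D\otimes C(\widehat Z)$. Hence D′ has continuous trace, and the dual action makes its spectrum Y′ a principal $\widehat Z$-bundle over Y.

The group $\widehat Z\rtimes\Gamma$ acts minimally on Y′. Its subgroup N commutes with $\widehat Z$, so N is normal and cocompact. Lemma 2.2(b) fibres Y′ into Γ-minimal sets over a space of dimension at most r.

By stabilization, D⋊Γ is Morita equivalent to (D′⊗𝒦)⋊(Γ/Z), with the same action on Y′. After localizing at cost r, the fibres have level ≤ h(Γ) − r by induction. ∎

## 4. Simply connected groups of type R

Let M be a simply connected Lie group whose Lie algebra 𝔪 is of type R. Let 𝔯 be its radical, 𝔫 its nilradical and 𝔰 a Levi subalgebra, with corresponding subgroups R, N and S. The group S is compact, because the Killing form of 𝔰 is negative definite.

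Let 𝔠 be a Cartan subalgebra of the centralizer of 𝔰 in 𝔯. We call (𝔰,𝔠) a **frame** of 𝔪. Complete reducibility under 𝔰 and the inclusion [𝔪,𝔯] ⊂ 𝔫 give 𝔯 = 𝔠 + 𝔫.

**Proposition 4.1.** *Let a finitely generated virtually nilpotent group Δ act on M by automorphisms that preserve 𝔰 and 𝔠 and whose eigenvalues on 𝔪 have modulus one. Then C\*(M⋊Δ) has level at most*
$$\tfrac32\dim\mathfrak r+p+h(\Delta),$$
*where p ≤ (dim 𝔪)² is the dimension of the Zariski closure of the image of Δ in Aut(𝔪).*

*Proof.* **Step 1: a semisimple splitting.** We use the construction of Auslander and Green [AG].

For X ∈ 𝔠, let δ(X) be the semisimple part of ad X on 𝔪. By the weight decomposition for the nilpotent algebra 𝔠, the δ(X) are commuting derivations that depend linearly on X. They have imaginary spectrum and annihilate 𝔰 + 𝔠. Also δ vanishes on 𝔠∩𝔫, so it defines a linear map on 𝔯/𝔫.

Let T ⊂ Aut(𝔪) = Aut(M) be the closure of exp δ(𝔯). This is a torus that fixes 𝔰 + 𝔠 pointwise. It therefore acts faithfully on 𝔫, so dim T ≤ ½ dim 𝔫. Put
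$$K=S\times T,\qquad L=M\rtimes T=R\rtimes K .$$

Let φ: R → T be the homomorphism with differential δ. Since K acts trivially on R/N, the map (x,k) ↦ φ(x)k is a homomorphic retraction L → K. Its kernel U is simply connected and solvable. Its Lie algebra 𝔲 is spanned by 𝔫 and the elements X − δ(X) with X ∈ 𝔠, all of which are ad-nilpotent. By Lie's theorem U is nilpotent, and
$$L=U\rtimes K .$$

We use two groups of characters of L, both trivial on N. The first is $\widehat T$, the dual of L/M. The second is the vector group W of characters that factor through the projection L/N = (R/N)×K → R/N. Restriction identifies W with the dual of U/N.

**Step 2: the automorphisms.** Let $\bar\Delta$ be the image of Δ in Aut(𝔪). Choose a nilpotent normal subgroup Δ₁ of finite index in $\bar\Delta$ whose Zariski closure is connected. Let P¹ be the group of real points of this closure.

Then P¹ = U′×T′, with U′ unipotent and T′ the real points of an algebraic torus. The weights of T′ have modulus one on a Zariski dense subgroup, so T′ is compact. Put $P=\bar\Delta P^1$. This is a semialgebraic group of dimension p, containing P¹ with finite index.

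The group P preserves the frame, so δ is P-equivariant. Hence P acts on L and preserves N, U and K. Every derivation of 𝔪 maps 𝔯 into 𝔫. So P¹ acts trivially on 𝔯/𝔫, and therefore on T and W. Since Aut(𝔰) is compact, U′ acts trivially on all of K.

The group
$$\mathcal G=(\widehat T\times W)\rtimes P$$
acts on C\*(L), with characters acting by multiplication. Put $\Gamma=\widehat T\rtimes\Delta$. It is finitely generated and virtually nilpotent, with h(Γ) = dim T + h(Δ).

Identify $C^*(\widehat T)$ with C(T) = C((T⋊Δ)/Δ). Comparing covariant representations gives
$$C^*(L)\rtimes\Gamma\cong\big(C^*(M)\otimes C((T\rtimes\Delta)/\Delta)\big)\rtimes(T\rtimes\Delta).$$
By Green's theorem this is Morita equivalent to C\*(M⋊Δ). It remains to bound the level of C\*(L)⋊Γ.

**Step 3: localizing over 𝔫\*.** Let 𝒜 be the image of L⋊P in GL(𝔫\*). It is the product of the images of U, K and P, so it is semialgebraic.

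On any irreducible subquotient of 𝔫\*, the normal subgroup U acts unipotently, hence trivially. The same then holds for U′, which is normal in K⋊P. As (K⋊P)/U′ is compact, every irreducible subquotient has an invariant inner product.

The Kirillov map $\mathfrak u^*/U\to\widehat U$ is a homeomorphism [Br]. For a closed 𝒜-invariant set F ⊂ 𝔫\*, put
$$\tilde F=\{\xi\in\mathfrak u^*:\xi|_{\mathfrak n}\in F\},\qquad B_F=\big(C^*(U)|(\tilde F/U)\big)\rtimes K .$$
Characters that are trivial on N act on 𝔲\*/U through translations by $\mathfrak n^\perp$. Hence 𝒢 acts on $B_F$. A continuous invariant map f: F → X makes $B_F\rtimes\Gamma$ a C₀(X)-algebra with fibres $B_{f^{-1}(x)}\rtimes\Gamma$. For F = 𝔫\* we have $B_F=C^*(L)$.

Take a composition series $0=V_0\subset\dots\subset V_k=\mathfrak n^*$ of 𝒜-modules. Let 𝒜v be a closed orbit in $\mathfrak n^*/V_j$, and let O be its preimage in $\mathfrak n^*/V_{j-1}$. Then O/𝒜 is the quotient of the affine fibre over v by the stabilizer $\mathcal A_v$.

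The stabilizer acts on this fibre through a group of Euclidean isometries. That group is semialgebraic, hence closed, so it acts properly. Therefore O/𝒜 is locally compact and Hausdorff, of dimension at most $\dim V_j/V_{j-1}$ (by the slice theorem; see [Pal]). In particular the orbits in O are closed.

Apply this for j = k, …, 1. At total cost dim 𝔫, we are reduced to the algebras $B_F\rtimes\Gamma$ with F a single closed orbit.

**Step 4: these $B_F$ have continuous trace.** The group (W×L)⋊P acts transitively on $\tilde F$. The L-orbits are closed, because unipotent orbits are closed and K is compact. Thus $\tilde F/L\cong(W\rtimes P)/Q$ for a closed subgroup Q.

An algebra whose primitive spectrum maps equivariantly to a homogeneous space is induced from its fibre [Ech]. So
$$B_F\cong\operatorname{Ind}_Q^{W\rtimes P}E,\qquad E=(C^*(U)|K\pi)\rtimes K$$
for some $\pi\in\widehat U$. The algebra E is Morita equivalent to a twisted group algebra of the compact group $K_\pi$. So it is a direct sum of elementary algebras.

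Local sections of W⋊P → (W⋊P)/Q show that $B_F$ is a locally trivial field with fibre E over a manifold. Hence $B_F$ has continuous trace, and its spectrum is a manifold in which the (W⋊P)-orbits are open. So $B_F$ is the direct sum of its restrictions to the 𝒢-orbits. Fix one such orbit Y.

**Step 5: localizing to Γ-minimal sets.** Apply Lemma 2.2(a) to Y and the groups
$$\widehat T\times P^1\subset\widehat T\rtimes P\subset\mathcal G .$$
At cost dim W = dim 𝔯 − dim 𝔫, we pass to sets that are minimal for $\widehat T\rtimes P$.

Let $C_0=P^1$ and $C_{j+1}=[P^1,C_j]$. Define closed subgroups of P by
$$\Lambda_j=\overline{\bar\Delta C_j},\qquad\Lambda_j'=\overline{\Delta_1C_j}.$$
Then $\Lambda'_{j+1}$ has finite index in $\Lambda_{j+1}$. It is normal in $\Lambda_j$, since both $\bar\Delta$ and $C_j$ normalize it.

It is also cocompact in $\Lambda_j$. Indeed, the corresponding term of the lower central series of Δ₁ is Zariski dense in $C_j$. So its image spans the vector part of $C_j/C_{j+1}$, which is the product of a vector group and a compact group.

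Now Λ₀ = P, and for large j the group $\Lambda_j$ is the closure of $\bar\Delta$. Apply Lemma 2.2(b) successively to
$$\widehat T\times\Lambda'_{j+1}\subset\widehat T\rtimes\Lambda_{j+1}\subset\widehat T\rtimes\Lambda_j .$$
At total cost at most p, we reach closed Γ-minimal subsets of Y. By Theorem 3.1 the corresponding crossed products have level ≤ dim T + h(Δ).

Adding the costs gives level ≤ dim 𝔯 + p + dim T + h(Δ), as required. ∎

## 5. Proof of Theorem A

We use that polynomial growth passes to closed subgroups and quotients [Gu]. We also use Gromov's theorem that finitely generated groups of polynomial growth are virtually nilpotent.

**Lemma 5.1.** *Let G be a compactly generated Lie group of polynomial growth such that all eigenvalues of Ad(G) have modulus one. Let (𝔰,𝔠) be a frame of its Lie algebra. Then G = G₀Δ for a finitely generated virtually nilpotent subgroup Δ that normalizes 𝔰 and 𝔠.*

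*Proof.* Levi subalgebras are conjugate, and so are the Cartan subalgebras of a solvable algebra. So the stabilizer of the frame meets every component of G. Among its closed subgroups that meet every component, choose H of minimal dimension. Passing to an open subgroup, we may assume that Φ = H/H₀ is finitely generated. Then Φ is virtually nilpotent. It suffices to show that H is virtually nilpotent.

The quotient of 𝔥 by its radical is compact. Conjugacy of maximal tori in that quotient, followed by conjugacy in the solvable preimage of a maximal torus, shows that all Cartan subalgebras of 𝔥 are H₀-conjugate. So the normalizer in H of a Cartan subalgebra meets every component of H. By minimality, 𝔥 is nilpotent.

Let $T_H$ be the maximal compact subgroup of H₀, which is a central torus. Let V be the abelianization of $H_0/T_H$, which is a vector group. Choose a nilpotent normal subgroup Φ₁ of finite index in Φ whose image in $GL(\mathfrak t_H\oplus V)$ has connected Zariski closure.

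On $\mathfrak t_H$, the group Φ₁ acts by integer matrices whose eigenvalues have modulus one. By Kronecker's theorem its weights have finite order, and by connectedness they are trivial. So Φ₁ acts unipotently on $\mathfrak t_H$.

The weight decomposition gives V = V₁⊕V′ as a Φ-module, where Φ₁ is unipotent on V₁ and has no nonzero fixed vector in V′. Dividing H by the preimage of V₁ in H₀ gives an extension of Φ by V′. A finite-dimensional module of a nilpotent group with no nonzero fixed vector has vanishing cohomology [Ro]. So H²(Φ₁,V′) = 0, and H²(Φ,V′) = 0 by transfer.

The extension therefore splits. The preimage in H of a complement is closed, meets every component of H, and has codimension dim V′. By minimality, V′ = 0.

Thus the preimage H₁ of Φ₁ acts unipotently on $\mathfrak t_H$ and on V, and hence on 𝔥. Kolchin's theorem gives a finite series of normal subgroups of H₀ on whose factors H₁ acts trivially. Since H₁/H₀ is nilpotent, so is H₁. ∎

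Now let G be as in Theorem A. By Losert's theorem [Lo], G has a maximal compact normal subgroup C, and $\bar G=G/C$ is a closed subgroup of a semidirect product of a simply connected nilpotent Lie group by a compact Lie group. In particular all eigenvalues of $\operatorname{Ad}(\bar G)$ have modulus one. Fix a frame and a subgroup $\Delta\subset\bar G$ as in Lemma 5.1.

**The second countable case.** By Mackey's analysis for C, the algebra C\*(G) is a countable direct sum of algebras Morita equivalent to twisted algebras C\*(H,ω), with H open in $\bar G$. Each C\*(H,ω) is a quotient of C\*(G′), where the Lie group G′ is a central extension of H by 𝕋.

The eigenvalues of Ad(G′) have modulus one. The derived algebra of the preimage of 𝔰, together with the preimage of 𝔠, is a frame of 𝔤′. It is normalized by the preimage of Δ∩H.

We have $H=\bar G_0(\Delta\cap H)$. The Schur cover $(\Delta\cap H)^\sharp$ maps to G′ over Δ∩H, so it acts by conjugation on the universal cover M of G′₀. The resulting homomorphism
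$$M\rtimes(\Delta\cap H)^\sharp\longrightarrow G'$$
is surjective and open.

By Proposition 4.1 and (2.1), C\*(G′) has level at most
$$m=\tfrac32n+n^2+h(\Delta)^2,\qquad n=\dim\bar G+1 .$$
This bound does not depend on H or ω. So C\*(G) has level ≤ m.

**The general case.** By the Kakutani–Kodaira theorem, C\*(G) is the closure of the directed union of its direct summands C\*(G/C′), where C′ ⊂ C is compact and normal and G/C′ is second countable. The number m depends only on $\bar G$ and Δ, so all these summands have level ≤ m. Every irreducible representation factors through one of them. The assertions on decomposition rank and primitive quotients follow.

**AF embedding.** Let G be second countable and put A = C\*(G). Since G is amenable, A is nuclear and satisfies the UCT [Tu]. By what we have proved, the points of Prim A are closed. Choose a dense sequence $(x_k)$ in Prim A, and densely defined lower semicontinuous traces $\tau_k$ on A with kernels $x_k$.

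Let e ∈ A be strictly positive. Put $e_n=(e-1/n)_+$, $O_n=\{x:e_n\notin x\}$ and $O_0=\emptyset$. The open sets
$$O_n'=O_n\setminus\big(\{x_1,\dots,x_n\}\cap O_{n-1}\big)$$
cover Prim A, and each $x_k$ lies in only finitely many of them.

Let $a_n$ be a strictly positive contraction in the intersection of $\overline{e_nAe_n}$ with the ideal corresponding to $O'_n$. Then $b=\bigoplus_n2^{-n}a_n$ is full in A⊗𝒦. The ranks satisfy $d_{\tau_k}(a_n)\le d_{\tau_k}(e_n)<\infty$, and $d_{\tau_k}(a_n)=0$ for large n. So each $\tau_k\otimes\operatorname{Tr}$ is bounded on the hereditary subalgebra B generated by b. A weighted sum of these traces is a faithful tracial state on B.

A separable nuclear UCT algebra with a faithful tracial state embeds into a simple AF algebra ([TWW] and [Sch, Thm. A]). Since A⊗𝒦 ≅ B⊗𝒦, the same holds for A. ∎

## 6. Connected groups

### Proof of Theorem B

A connected Lie group has polynomial growth exactly when its Lie algebra is of type R [Gu, Je]. The numerical bound is Proposition 4.1 with Δ trivial, applied to the universal cover.

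Theorem A gives (2)⇒(3) and (2)⇒(4). Each of (3) and (4) implies (1), by [KW, Thm. 5.3] applied to the primitive quotients. A quasidiagonal set of operators contains no non-unitary isometry, so (1)⇒(5).

It remains to show that (5) fails if (2) fails. We adapt the minimal quotients of [AM] and the radial reduction of [BB1, §3]. Dividing by a compact normal subgroup, we may assume that G is a Lie group. Its Lie algebra is not of type R, and it has compact Levi factor by amenability.

**A quotient acting by similarities.** Choose a quotient 𝔮 of 𝔤 that is not of type R and has minimal dimension. Its radical is nonzero, so it has a minimal nonzero abelian ideal V. The quotient 𝔮/V is of type R.

The image of 𝔮 in 𝔤𝔩(V) is irreducible. It therefore has the form 𝔰′⊕𝔷, where 𝔰′ is compact semisimple and 𝔷 lies in a commuting field of scalars, ℝ or ℂ. Since 𝔮 is not of type R, some X ∈ 𝔮 acts on V as a scalar λ ∈ 𝔷 with Re λ ≠ 0.

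The generalized eigenspaces of ad X for imaginary eigenvalues form a subalgebra 𝔥 with 𝔮 = V⊕𝔥. The centralizer of V in 𝔥 is an ideal of 𝔮, and the quotient by it is not of type R. By minimality this ideal is zero, so 𝔥 ≅ 𝔰′⊕𝔷.

The corresponding connected group H ⊂ GL(V) consists of similarities for a suitable inner product. We have H = K×exp(ℝλ), where K is a compact group of isometries. The group V⋊H has trivial centre, so it is the adjoint group of 𝔮. Hence it is a quotient of G.

**The isometry.** Represent $C^*(V\rtimes H)=C_0(\widehat V)\rtimes H$ on L²(Hξ), for some ξ ≠ 0, by multiplications and translations. This representation π is irreducible.

Identify the K-invariant vectors with L²(ℝ), using the logarithm of the norm as coordinate. Use radial functions and average over K. We find that the image of π contains the operators $M_f\,C_g$ on L²(ℝ), extended by zero on the orthogonal complement. Here $M_f$ is multiplication by f ∈ C₀([−∞,∞)), and $C_g$ is convolution by g ∈ L¹(ℝ). In particular the image contains 𝒦(L²(ℝ)).

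Let χ be the indicator function of (−∞,0]. If f(−∞) = 1, then $M_\chi C_gM_\chi-M_fC_g$ is compact. So the Wiener–Hopf operator $M_\chi C_gM_\chi$ lies in the image of π.

Take $g(t)=-2e^t\chi(t)$. Then $|1+\hat g|=1$, so $1+C_g$ is unitary. It maps L²((−∞,0]) into itself, with range orthogonal to $e^t\chi(t)$, because $\int g(t)e^t\,dt=-1$. Thus $1+M_\chi C_gM_\chi$ is a non-unitary isometry. ∎

### Proof of Theorem C

By Iwasawa's local splitting theorem [Iw], G is a quotient of $C\times\tilde G$. Here C is a compact normal subgroup, and $\tilde G$ is the universal cover of the Lie group G/C. The space Prim C\*(G/C) is T₁. By [MR], $\tilde G=S\times M$ with S semisimple and M of type R.

So C\*(G) is a quotient of C\*(S)⊗C\*(C×M). The second factor has finite decomposition rank by Theorem A.

The central and infinitesimal characters give a continuous map
$$\operatorname{Prim}C^*(S)\to\widehat{Z(S)}\times\mathbb C^{\operatorname{rank}\mathfrak s_{\mathbb C}}$$
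into a finite-dimensional space [BD]. Only finitely many irreducible representations have a given infinitesimal character and contain a given K-type [HC]. Only countably many K-types have a given central character. So the fibres of C\*(S) are type I algebras with countable spectrum.

By Baire's theorem such an algebra has a composition series with elementary factors, so it is AF. Lemma 2.1 now gives dr C\*(S) < ∞. Finiteness of dr passes to tensor products and quotients. ∎

## 7. Both hypotheses of Theorem B are needed

**Proposition 7.1.** *Let H = ℝ⋊ℤ/2 act on ℝ² by* $a_t(x,y)=(e^tx,e^{-t}y)$ *and w(x,y) = (y,x). The solvable group G = ℝ²⋊H has two components and exponential growth, yet dr C\*(G) ≤ 3.*

*Proof.* The identity component is not of type R, so the growth is exponential [Gu]. The dual action is isomorphic to the given one, so C\*(G) ≅ C₀(ℝ²)⋊H. Fibre this algebra over ℝ using the invariant function xy. Each nonzero level set consists of one or two closed orbits with finite stabilizers, so its fibre is AF.

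The zero level set consists of the origin and the two free orbits of (±1,0). Its fibre is an extension
$$0\to\mathcal K\oplus\mathcal K\to A_0\xrightarrow{\ q\ }C^*(H)\to0,$$
and the free orbits give representations $\pi_\pm$ of A₀ on L²(H).

Let σ be the natural representation of H on L²(H/⟨w⟩) = L²(ℝ). The set
$$\Omega=\{a_t:t<0\}\cup\{a_tw:t\ge0\}$$
maps bijectively onto H/⟨w⟩. This gives an isometry J: L²(ℝ) → L²(H) with range L²(Ω).

The set Ω is invariant under each left translation up to a bounded set. As h → ∞ in H, the point h·(±1,0) tends to 0 within Ω and to infinity outside Ω. Checking on products of elements of $C_c(\mathbb R^2)$ and $C_c(H)$ therefore gives
$$\pi_\pm(a)-J\sigma(q(a))J^*\in\mathcal K\qquad(a\in A_0).$$

The algebra C\*(H) has finite-dimensional fibres over [0,∞), so dr C\*(H) ≤ 1. In particular σ is quasidiagonal. Hence 𝒦⊕𝒦 has an approximate unit of projections that is quasicentral in A₀. For such an extension, dr is the maximum of the ranks of the ideal and the quotient [KW, Prop. 6.1]. So dr A₀ ≤ 1, and Lemma 2.1 finishes the proof. ∎

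**Proposition 7.2.** *For the connected group G = ℝ²⋊SL₂(ℝ), the algebra C\*(G) is strongly quasidiagonal, although G has exponential growth and Prim C\*(G) is not T₁.*

*Proof.* The last two assertions follow from [Gu] and [MR]. Irreducible representations that are trivial on ℝ² have image the compact operators, so they are quasidiagonal.

Any other irreducible representation π is induced from an amenable subgroup, so it factors through $C_r^*(G)$. The ideal C₀(ℝ²∖{0})⋊SL₂(ℝ) is Morita equivalent to C₀(ℝ), so π maps it onto 𝒦. By exactness of SL₂(ℝ), the algebra B = π(C\*(G))/𝒦 is a quotient of $C_r^*(SL_2(\mathbb R))$. In particular B is CCR, and it is non-unital unless it is zero.

The algebra $C_r^*(SL_2(\mathbb R))$ is Morita equivalent to
$$c_0\ \oplus\ C_0([0,\infty))\ \oplus\ \{f\in C_0([0,\infty),M_2):f(0)\text{ is diagonal}\}$$
(see [BCH, §4]). We claim that each of its quotients has K₁ = 0 and free K₀.

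This holds for C₀(F) with F ⊂ [0,∞) closed, since the one-point compactification of F embeds in an interval. It remains to treat the algebra of functions in C₀(F,M₂) that are diagonal at 0 ∈ F. This is an extension of ℂ² by C₀(F∖{0},M₂). Comparison with the corner C₀(F) shows that the exponential map is onto, so K₁ = 0. Its K₀ is an extension of a subgroup of ℤ² by the free group $C_c(F\setminus\{0\},\mathbb Z)$, so it is free.

The UCT now gives KK¹(B,ℂ) = 0. By Voiculescu's theorem a non-unital essential extension by 𝒦 is absorbing, so our extension splits. Thus π(C\*(G)) = σ(B) + 𝒦 for a representation σ of B. Every representation of a CCR algebra is quasidiagonal [Ha], so π is quasidiagonal. ∎
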